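\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\it Proof.}\hspace{2ex}}
\newcommand{\epf}{\hspace*{\fill}\rule{1ex}{1.4ex}\vspace{1em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\p}{\partial}
\newcommand{\res}{\operatorname{Res}}
\newcommand{\bres}{\overline{\operatorname{Res}}}
\newcommand{\rint}{\int^{\rm reg}}
\newcommand{\cdr}{\Omega^{\rm ch}_{X}}

\title{{\bf Calabi-Yau sigma models to all orders\\ in the large-volume expansion}}
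\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The supersymmetric nonlinear sigma model on a Hermitian manifold is
constructed, to all orders in the large-volume expansion, as a sheaf of full
field algebras over $\C[[t]]$. At every order its operator product expansion
is associative and absolutely convergent, with single-valued multiple
polylogarithms as coefficients. For a compact Ricci-flat K\"ahler manifold of
complex dimension $d$, we prove that the metric can be corrected order by
order so that the model has a holomorphic and an antiholomorphic $N=2$
superconformal structure, each of central charge $3d$. This establishes a
perturbative form of the conjecture that Calabi-Yau sigma models are
superconformal. We also show that eigenforms of the Laplacian generate modules
for the superconformal algebras, and that the half-twisted model is the
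cohomology of the chiral de Rham complex.
\end{abstract}

\tableofcontents

\section{Introduction}

A nonlinear sigma model is a quantum field theory of maps from a surface to a
Riemannian manifold. Physicists conjectured in the 1980s that the
supersymmetric model with a Calabi-Yau target is an $N=(2,2)$ superconformal
field theory \cite{CHSW}, \cite{ACG}. In their computations the Ricci-flat
metric has to be corrected at four loops \cite{GVZ}, and Nemeschansky and Sen
\cite{NS} gave a physical argument that suitable corrections exist at every
order. This conjecture is the physical basis of mirror symmetry.

Sigma models were the motivation for Huang's meromorphic open-string vertex
algebras \cite{H1}. His proposal was to build these models on the
associativity of the operator product expansion, which should survive when
conformal invariance fails. In \cite{H2} he attached such algebras and their
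modules to Riemannian manifolds and found the Laplacian among the components
of the vertex operators. Fermions were added by Fang, Huang and Qi
\cite{FHQ}. In Section 8 of \cite{H3}, Huang posed the problem of constructing
the $N=2$ superconformal theory of a Calabi-Yau manifold. He predicted there
that eigenfunctions and eigenforms should generate modules carrying the
superconformal symmetry.

The chiral de Rham complex of Malikov, Schechtman and Vaintrob \cite{MSV} is
another step in this direction. Heluani \cite{He} found two commuting $N=2$
structures in its smooth version on a Calabi-Yau manifold. But the fields in
all these constructions are meromorphic in one variable $z$, whereas the sigma
model couples $z$ to $\bar z$. The mathematical work \cite{Ng}, \cite{GW} on
the full model concerns the renormalization of the bosonic action. Moriwaki
\cite{Mo} constructed deformations of full theories by products of a
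holomorphic and an antiholomorphic current. We know of no earlier construction
of the operator algebra of the sigma model on a general Calabi-Yau manifold,
even as a formal series.

In this paper we give such a construction. We keep Huang's associativity and
replace his rational functions by single-valued multiple polylogarithms. The
resulting notion is a variant of the full field algebras of Huang and Kong
\cite{HK} in which scale invariance is not assumed. To every Hermitian manifold
$(X,g)$ we attach a sheaf of such algebras over $\C[[t]]$, where $g/t$ plays
the role of the metric (Theorem \ref{hermitian}). Our main result is Theorem
\ref{main}: {\it if $X$ is compact and $g$ is a Ricci-flat K\"ahler metric,
then the inverse metric has corrections, at all orders in $t$, for which this
sheaf is $N=(2,2)$ superconformal with central charge $3\dim_{\C}X$.} The
corrections are unique once their harmonic parts are chosen. An eigenfunction
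of the Dolbeault Laplacian with eigenvalue $\theta$ generates a module of
lowest conformal weights $t\theta+O(t^{2})$, and the same holds for eigenforms
with a shift by their degrees (Theorem \ref{spectrum}). This confirms Huang's
prediction for functions and forms.

We use several known ideas. The first is to regard the sigma model as the
perturbation of a chiral times an antichiral $\beta\gamma$-$bc$ system by the
inverse metric. This first-order formalism was developed by Losev, Marshakov
and Zeitlin \cite{LMZ}, who derived the one-loop equations; see also
\cite{Ne}, \cite{Z}, \cite{FLN}. The second is to define a perturbation by a
differential equation in the coupling, as in \cite{RSZ}, \cite{GM}, \cite{Ho}.
Holland and Hollands \cite{HH} proved associativity in this way for
perturbative $\phi^{4}$ theory. The first-order Ward identities in Section 4
are those behind Dixon's argument \cite{D} for exact marginality.

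At infinite volume every function on $X$ has weight zero, so the condition on
the $j$-th correction to the metric appears one order after the correction
itself. We have to show that the obstruction at that order is a closed form
without harmonic part. The second property comes from an identity of
Tian-Todorov type \cite{Ti}, \cite{To}. We obtain the first by differentiating
in $t$, a device reminiscent of the work of De Wilde and Lecomte \cite{DL} on
star products.

All our results concern formal series in $t$ and genus zero. We do not prove
convergence in $t$ or unitarity, and instantons are invisible in this
expansion. In particular, the comparison with Gepner models that is part of
Huang's problem is not addressed.

Section 2 defines the algebras. Section 3 constructs their deformations and
contains all the analysis that we need on configuration spaces. Section 4
gives a criterion for a deformation to remain superconformal. The sheaf on a
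Hermitian manifold is constructed in Section 5, and the main theorem is proved
in Section 6. Section 7 treats eigenforms and correlation functions on the
sphere.

\section{Definition of polylogarithmic full field algebra}

In this section, we introduce our class of functions and the algebras built on
it. Signs follow the Koszul rule, $[\cdot,\cdot]$ is the supercommutator, and
$\ell(z)=\log|z|^{2}$.

Let $C_{n}$ be the space of $n$-tuples of distinct complex numbers,
$\Gamma_{n}$ its fundamental group, and $\cO_{n}=\C[z_{i},(z_{i}-z_{j})^{-1}]$.
Let $\mathcal{I}_{n}$ be the space of homotopy invariant iterated integrals of
the forms $d\log(z_{i}-z_{j})$, viewed as functions on the universal cover of
$C_{n}$. Let $\cH_{n}$ be its $\cO_{n}$-span. We use the following results of
Chen \cite{C} and Brown \cite[Sections 3 and 5]{B1}.

\begin{enumerate}
\item[(H1)] $\cH_{n}$ is an algebra closed under differentiation. Every closed
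one-form with coefficients in $\cH_{n}$ has a primitive in $\cH_{n}$.
\item[(H2)] $\cH_{n}=\cO_{n}\otimes\mathcal{I}_{n}$. As a $\Gamma_{n}$-module,
$\mathcal{I}_{n}$ is the coordinate ring of the prounipotent completion of
$\Gamma_{n}$.
\item[(H3)] Each operator $\p/\p z_{i}$ is surjective on $\cH_{n}$.
\end{enumerate}

Multiplication embeds $\cH_{n}\otimes\overline{\cH}_{n}$ in the real-analytic
functions on the universal cover. Its single-valued elements form the algebra
$$\cP_{n}=(\cH_{n}\otimes\overline{\cH}_{n})^{\Gamma_{n}}$$
of {\it single-valued multiple polylogarithms} with rational coefficients. For
example, $\cP_{0}=\C$, $\cP_{1}=\C[z,\bar z]$, and $\cP_{2}$ is generated by
$\cO_{2}$, $\overline{\cO}_{2}$ and $\ell(z_{1}-z_{2})$.

\begin{lemma}\label{expansion}
Let $\varphi(\lambda_{1},\dots,\lambda_{l})$ be a Laurent polynomial map,
depending holomorphically on parameters, from a punctured polydisc
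$0<|\lambda_{j}|<\rho_{j}$ to $C_{n}$. For $f\in\cP_{n}$ there is a unique
expansion
\begin{equation}\label{exp}
f\circ\varphi=\sum_{p,q\in\Z^{l},\;r\in\N^{l}}c_{p,q,r}
\prod_{j}\lambda_{j}^{p_{j}}\bar\lambda_{j}^{q_{j}}\ell(\lambda_{j})^{r_{j}},
\end{equation}
with $p,q$ bounded below and $r$ bounded. It converges absolutely and locally
uniformly and can be differentiated termwise. Moreover:
\begin{enumerate}
\item For $f\in\cP_{k+n}$ and
$\varphi=(z_{0}+\lambda u_{1},\dots,z_{0}+\lambda u_{k},z_{1},\dots,z_{n})$,
the coefficients lie in $\cP_{1+n}\otimes\cP_{k}$ as functions of
$(z_{0},\dots,z_{n})$ and $u$.
\item For $f\in\cP_{1+n}$ and $\varphi=(z_{i}+\lambda,z_{1},\dots,z_{n})$ or
$(\lambda^{-1},z_{1},\dots,z_{n})$, the coefficients lie in $\cP_{n}$.
\end{enumerate}
\end{lemma}
\pf
Consider the polynomials in the $\log\lambda_{j}$ whose coefficients are
meromorphic on the polydisc, with poles only on
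$\lambda_{1}\cdots\lambda_{l}=0$. They form a ring that contains
$\varphi^{*}\cO_{n}$ and is closed under primitives of closed one-forms. By
induction on the length of iterated integrals, it contains every branch of
$\varphi^{*}\cH_{n}$. Multiplying by conjugates gives an expansion of
$f\circ\varphi$. Since $f$ is single-valued, the logarithms occur only in the
combinations $\log\lambda_{j}+\log\bar\lambda_{j}$.

For Part 1, the same induction shows that the expansion of an element of
$\cH_{k+n}$ has coefficients in $\cH_{1+n}\otimes\cH_{k}$. Indeed, this is
clear for $\cO_{k+n}$. Suppose that it holds for the first derivatives of a
function. The $\lambda$-derivative determines every coefficient except the
constant term. The derivatives of the constant term lie in
$\cH_{1+n}\otimes\cH_{k}$, which is closed under primitives by (H1) and the
K\"unneth formula. Finally, the coefficients for $f$ are single-valued by
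uniqueness, so they lie in $\cP_{1+n}\otimes\cP_{k}$. Part 2 is proved in the
same way.
\epf

A function $f(u)$ is {\it log-homogeneous of degree} $(p,q)\in\Z^{2}$ if
$\lambda^{-p}\bar\lambda^{-q}f(\lambda u)$ is a polynomial in $\ell(\lambda)$.
In Part 1, setting $\lambda=1$ gives a series
$$\iota_{u}f=\sum_{p,q}c_{p,q,0}$$
whose $(p,q)$-term is log-homogeneous of degree $(p,q)$ in $u$. It converges
absolutely to $f(z_{0}+u,z)$ when
\begin{equation}\label{domain}
\max_{i}|u_{i}|<\min_{j\ge1}|z_{j}-z_{0}|.
\end{equation}

\begin{defn}
{\rm Let $R$ be $\C[[t]]$ or $\C[t]/(t^{s})$, $s\ge1$. A {\it polylogarithmic
full field algebra over $R$}, or {\it field algebra} for short, is a vector
space $F=\coprod_{h,\bar h\in\frac12\N}F_{h,\bar h}$, with $F_{h,\bar h}$ of
parity $2h+2\bar h$, together with maps $m_{n}=\sum_{j}t^{j}m_{n}^{(j)}$ for
$n\in\N$, where
$$m_{n}^{(j)}:F^{\otimes n}\to\prod_{h,\bar h}(F_{h,\bar h}\otimes\cP_{n}).$$
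We extend $m_{n}$ multilinearly to power series in $t$, and write
$m_{n}(a_{1},z_{1};\dots;a_{n},z_{n})$ or $m_{n}(a,z)$ for its values. Let
$P_{h,\bar h}$ be the projection to weight $(h,\bar h)$. The axioms are:
\begin{enumerate}
\item {\it Homogeneity}: For $a_{i}\in F_{h_{i},\bar h_{i}}$, the function
$P_{h,\bar h}m_{n}^{(j)}(a,z)$ is log-homogeneous of degree
$(h-\sum h_{i},\bar h-\sum\bar h_{i})$. It is zero if this pair is not in
$\Z^{2}$.
\item {\it Identity}: $m_{1}(a,0)=a$.
\item {\it Permutation}: $m_{n}$ is supersymmetric in the pairs
$(a_{i},z_{i})$.
\item {\it Associativity}: For $k,n\in\N$, degree by degree in $u$,
\begin{equation}\label{assoc}
\iota_{u}\,m_{k+n}(b,z_{0}+u;a,z)
=\sum_{h,\bar h}m_{1+n}\bigl(P_{h,\bar h}m_{k}(b,u),z_{0};a,z\bigr).
\end{equation}
\end{enumerate}
The {\it vacuum} is $\one=m_{0}$. A {\it derivation} is a homogeneous operator
$\delta$ with $\delta m_{n}(a,z)=\sum_{i}\pm m_{n}(\dots;\delta a_{i},z_{i};\dots)$.}
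\end{defn}

We write $F[[t]]$ for $\coprod F_{h,\bar h}[[t]]$. The {\it vertex operator} is
$$Y(a,z)b=m_{2}(a,z;b,0).$$
Each component of it is a finite combination of monomials
$z^{p}\bar z^{q}\ell(z)^{r}$. We denote by $a_{[p,q]}$ the coefficient of
$z^{p}\bar z^{q}\ell(z)^{0}$ in $Y(a,z)$. Define $T$ and $\bar T$ by
$m_{1}(a,z)=a+zTa+\bar z\bar Ta+\cdots$. By (\ref{assoc}) with $k=1$, applying
$T$ or $\bar T$ to $a_{i}$ differentiates $m_{n}(a,z)$ in $z_{i}$ or
$\bar z_{i}$.

\begin{rema}
{\rm In each weight and at each order in $t$, the right-hand side of
(\ref{assoc}) converges absolutely in the region (\ref{domain}). This is the
convergence property of \cite[Remark 1.2]{HK}. In particular,
$$Y(a,z_{1})Y(b,z_{2})=Y(Y(a,z_{1}-z_{2})b,z_{2})$$
for $|z_{1}|>|z_{2}|>|z_{1}-z_{2}|>0$, as in the associativity axiom of
\cite{H1}. The logarithms in the homogeneity axiom allow scale invariance to
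fail.}
\end{rema}

An element $A$ is {\it holomorphic} if $\bar TA=0$, and {\it antiholomorphic}
if $TA=0$. In these cases we write $Y(A,z)=\sum A_{(j)}z^{-j-1}$ or
$\sum A_{(j)}\bar z^{-j-1}$. Every statement about holomorphic elements below
has a conjugate statement with the same proof.

\begin{prop}\label{wardprop}
Let $A$ be holomorphic. Then
\begin{align}
m_{1+n}(A,x;a,z)&=\sum_{j<0}x^{-j-1}A_{(j)}m_{n}(a,z)\nonumber\\
&\quad+\sum_{i}\sum_{j\ge0}\pm(x-z_{i})^{-j-1}
m_{n}(\dots;A_{(j)}a_{i},z_{i};\dots),\label{ward}\\
[A_{(j)},Y(a,w)]&=\sum_{i\ge0}\binom{j}{i}w^{j-i}Y(A_{(i)}a,w).\label{comm}
\end{align}
For every $a$, the series $Y(a,w)A$ has no negative powers of $\bar w$. The
modes of holomorphic elements supercommute with those of antiholomorphic ones.
\end{prop}
\pf
The left-hand side of (\ref{ward}) is holomorphic in $x$. By (\ref{assoc}), the
second line consists of its principal parts at the points $z_{i}$. For large
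$x$ it equals $Y(A,x)m_{n}(a,z)$, so the first line is its polynomial part at
infinity. This proves (\ref{ward}). The residue theorem applied to
$x^{j}m_{3}(A,x;a,w;b,0)$ gives (\ref{comm}). The assertion about $Y(a,w)A$ is
(\ref{ward}) with $n=1$ and $x=0$. If $B$ is antiholomorphic, it gives
$B_{(j)}A=0$ for $j\ge0$, and the last assertion follows from the conjugate of
(\ref{comm}).
\epf

\section{Regularized integrals and formal deformations}

In this section, we show that every element of weight $(1,1)$ generates a
deformation to all orders. The first lemma belongs to the theory of
single-valued integration (see \cite{B2}, \cite{VZ}). We include a proof.

\begin{lemma}\label{primitive}
Let $w$ be the first coordinate on $C_{1+n}$. Then $\p_{\bar w}$ is surjective
on $\cP_{1+n}$.
\end{lemma}
\pf
Let $U$ be the prounipotent completion of $\Gamma=\Gamma_{1+n}$, and let $V$ be
a rational $U$-module. Since $\Gamma$ is Zariski dense in $U$, (H2) gives
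$$(\cH_{1+n}\otimes V)^{\Gamma}=\cO_{1+n}\otimes(\C[U]\otimes V)^{U}
\simeq\cO_{1+n}\otimes V,$$
naturally in $V$. So this functor of $V$ is exact. Apply it to the map
$\p_{\bar w}:\overline{\cH}_{1+n}\to\overline{\cH}_{1+n}$, which is surjective
by (H3).
\epf

For $f(w,z)\in\cP_{1+n}$, let $\res_{z_{i}}f$ and $\bres_{z_{i}}f$ be the
coefficients of $(w-z_{i})^{-1}$ and $(\bar w-\bar z_{i})^{-1}$ in its
expansion at $w=z_{i}$. Let $\res_{\infty}f$ and $\bres_{\infty}f$ be the
coefficients of $w^{-1}$ and $\bar w^{-1}$ in its expansion for large $w$. In
all four cases we mean the term without logarithm. These residues lie in
$\cP_{n}$ by Lemma \ref{expansion}.

Write $f=\p_{\bar w}\psi$ with $\psi\in\cP_{1+n}$. By Stokes' theorem, the
integral
$$\frac1\pi\int_{|w|<\rho,\;|w-z_{i}|>\epsilon}f\,d^{2}w$$
is a signed sum of the integrals of $\psi\,dw/2\pi\sqrt{-1}$ over the boundary
circles. For small $\epsilon$ and large $\rho$, it is therefore a series in the
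monomials $\epsilon^{2q}\ell(\epsilon)^{r}$ and $\rho^{2q}\ell(\rho)^{r}$. We
define the {\it regularized integral} $\rint_{w}f$ to be its constant term.
This is Hadamard's finite part. It commutes with complex conjugation.

\begin{prop}\label{stokes}
For $\psi\in\cP_{1+n}$,
\begin{equation}\label{st}
\rint_{w}\p_{\bar w}\psi=\res_{\infty}\psi-\sum_{i}\res_{z_{i}}\psi,\qquad
\rint_{w}\p_{w}\psi=\bres_{\infty}\psi-\sum_{i}\bres_{z_{i}}\psi.
\end{equation}
In particular, $\rint_{w}$ maps $\cP_{1+n}$ to $\cP_{n}$. It raises degrees of
log-homogeneity by $(1,1)$ and satisfies
\begin{gather}
\rint_{w}w^{p}\bar w^{q}\ell(w)^{r}=0,\label{scaleless}\\
\p_{z_{i}}\rint_{w}f=\rint_{w}\p_{z_{i}}f-\bres_{z_{i}}f.\label{move}
\end{gather}
\end{prop}
\pf
The constant term of the integral of $\psi\,dw/2\pi\sqrt{-1}$ over a boundary
circle is the corresponding residue. This gives the first formula in
(\ref{st}), and the second is its conjugate. Rescaling $w$ and $z$ rescales
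$\epsilon$ and $\rho$, which changes the constant term by a polynomial in the
logarithm of the scale. This proves the assertion about degrees. The integrand
in (\ref{scaleless}) has a primitive that is a finite sum of similar monomials,
and its residues at $0$ and $\infty$ agree.

For (\ref{move}), write $f=\p_{\bar w}\psi$. The operator $\p_{z_{i}}$ commutes
with all residues in (\ref{st}) except the one at $z_{i}$, for which
$\p_{z_{i}}\res_{z_{i}}\psi=\res_{z_{i}}(\p_{z_{i}}+\p_{w})\psi$. Now
$\res_{z_{i}}\p_{w}\psi=\bres_{z_{i}}\p_{\bar w}\psi$, because both are the
coefficient of $\ell(w-z_{i})$ in $\psi$.
\epf

The next result is a form of the ``expansion by regions'' used for Feynman
integrals. The point $w$ is either far from a cluster or a member of it.

\begin{prop}\label{regions}
For $f\in\cP_{1+k+n}$, degree by degree in $u$,
\begin{equation}\label{reg}
\iota_{u}\rint_{w}f(w,z_{0}+u,z)=\rint_{w}\iota_{u}f(w,z_{0}+u,z)
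+\rint_{v}\iota_{v,u}f(z_{0}+v,z_{0}+u,z).
\end{equation}
The integrals on the right are taken termwise.
\end{prop}
\pf
Write $f=\p_{\bar w}\psi$. Expansion commutes with differentiation, so all
three terms can be computed from (\ref{st}). It suffices to prove
\begin{align*}
{\rm(a)}&\quad\iota_{u}\res_{w=z_{j}}\psi=\res_{w=z_{j}}\iota_{u}\psi
\qquad(j\ge1),\\
{\rm(b)}&\quad\iota_{u}\res_{w=\infty}\psi=\res_{w=\infty}\iota_{u}\psi,\\
{\rm(c)}&\quad\iota_{u}\res_{w=z_{0}+u_{i}}\psi=\res_{v=u_{i}}\iota_{v,u}\psi,\\
{\rm(d)}&\quad\res_{w=z_{0}}\iota_{u}\psi=\res_{v=\infty}\iota_{v,u}\psi.
\end{align*}
Indeed, (a)--(c) account for the left-hand side of (\ref{reg}), and the two
sides of (d) occur on the right-hand side with opposite signs.

In each case we apply Lemma \ref{expansion} with two small variables
$\lambda,\nu$. Let $c_{p,q;p',q'}$ be the coefficient of
$\lambda^{p}\bar\lambda^{q}\nu^{p'}\bar\nu^{q'}$, without logarithms, in the
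resulting expansion of $\psi$. Passing to the variables $(\lambda,\lambda\nu)$
or $(\lambda\nu,\nu^{-1})$ acts linearly and invertibly on the two logarithms.
So it preserves the part of the expansion without logarithms.

For (a) and (b), replace $u$ by $\lambda u$ and put $w=z_{j}+\nu$ or
$w=\nu^{-1}$. The terms of degree $(p,q)$ on both sides are $c_{p,q;-1,0}$ in
(a) and $c_{p,q;1,0}$ in (b).

For (c), replace $u$ by $\lambda u$ and put $w=z_{0}+\lambda(u_{i}+\nu)$. The
residue on the left is taken in the variable $\lambda\nu$, and the one on the
right in $\nu$. The terms of degree $(p+1,q)$ on both sides are $c_{p,q;-1,0}$.

For (d), replace $u$ by $\lambda\nu u$ and put $w=z_{0}+\lambda$. On the left,
the expansion variable is $\lambda\nu$ and the residue is taken in $\lambda$.
On the right, the expansion variable is $\lambda\nu$ and the residue is taken
in $v=\nu^{-1}$. The terms of degree $(p,q)$ on both sides are
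$c_{p-1,q;p,q}$.
\epf

A dot will denote the derivative in $t$.

\begin{thm}\label{deform}
Let $(F,m^{(0)})$ be a field algebra over $\C$ and let $\cL\in F_{1,1}[[t]]$.
There is a unique field algebra $(F,m)$ over $\C[[t]]$ that reduces to
$m^{(0)}$ and satisfies
\begin{equation}\label{flow}
\dot m_{n}(a,z)=\rint_{w}m_{1+n}(\cL,w;a,z)\qquad(a_{i}\in F).
\end{equation}
Modulo $t^{s+1}$ it depends only on $\cL$ modulo $t^{s}$. The construction is
functorial in $(F,m^{(0)},\cL)$, and a derivation of $m^{(0)}$ that annihilates
$\cL$ is a derivation of $m$. The vacuum is unchanged, and
\begin{equation}\label{Tdot}
\dot T=-\cL_{[0,-1]},\qquad\dot{\bar T}=-\cL_{[-1,0]}.
\end{equation}
\end{thm}
\pf
Equation (\ref{flow}) determines the maps $m_{n}^{(s)}$ from the maps of lower
order. By Proposition \ref{stokes} and induction, they have coefficients in
$\cP_{n}$ and satisfy the homogeneity and permutation axioms. The assertions
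about dependence on $\cL$, functoriality and derivations follow by the same
induction. By (\ref{scaleless}), $\dot m_{0}=0$ and $\dot m_{1}(a,0)=0$.

Suppose that (\ref{assoc}) holds modulo $t^{s}$ for all $k$ and $n$. By
(\ref{flow}) and (\ref{reg}), the derivative of its left-hand side is
$$\rint_{w}\iota_{u}m_{1+k+n}(\cL,w;b,z_{0}+u;a,z)
+\rint_{v}\iota_{v,u}m_{1+k+n}(\cL,z_{0}+v;b,z_{0}+u;a,z).$$
Modulo $t^{s}$, this equals
\begin{align*}
&\sum_{h,\bar h}\rint_{w}m_{2+n}\bigl(\cL,w;P_{h,\bar h}m_{k}(b,u),z_{0};a,z\bigr)\\
&\qquad+\sum_{h,\bar h}m_{1+n}\Bigl(\rint_{v}P_{h,\bar h}m_{1+k}(\cL,v;b,u),z_{0};a,z\Bigr),
\end{align*}
which is the derivative of the right-hand side. Hence (\ref{assoc}) holds
modulo $t^{s+1}$.

Finally, $Ta=\p_{z}m_{1}(a,z)|_{z=0}$. So (\ref{move}) gives
$\dot Ta=\rint_{w}Y(\cL,w)Ta-\cL_{[0,-1]}a$, and the integral vanishes by
(\ref{scaleless}). The formula for $\bar T$ is the conjugate one.
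\epf

\section{Deformations of $N=(2,2)$ superconformal structures}

In this section, we reduce the superconformal invariance of a deformation to an
equation for one element. We first compute how a holomorphic field varies.

\begin{lemma}\label{current}
In Theorem \ref{deform}, let $A\in F$ and $\Lambda\in F[[t]]$. Suppose that,
modulo $t^{s}$, the element $A$ is holomorphic and
\begin{equation}\label{total}
A_{(0)}\cL=T\Lambda,\qquad A_{(1)}\cL=\Lambda,\qquad A_{(j)}\cL=0\quad(j\ge2).
\end{equation}
Then $A$ is holomorphic modulo $t^{s+1}$, and
\begin{equation}\label{Adot}
\dot A_{(j)}\equiv-\Lambda_{[-j,-1]}\pmod{t^{s}}.
\end{equation}
If $B\in F$ is holomorphic modulo $t^{s}$, then $A_{(j)}B$ and $TB$ are
independent of $t$ modulo $t^{s+1}$.
\end{lemma}
\pf
We compute modulo $t^{s}$. By (\ref{ward}) and (\ref{total}),
$$Y(\cL,w)A=A_{(-1)}m_{1}(\cL,w)-\p_{w}\bigl(w^{-1}m_{1}(\Lambda,w)\bigr).$$
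This has no term in $w^{-1}$, so $\dot{\bar T}A=0$ by (\ref{Tdot}). Similarly,
\begin{align*}
m_{3}(\cL,w;A,z;a,0)&=\p_{w}\frac{Y(\Lambda,w)a}{z-w}
+\sum_{j<0}z^{-j-1}A_{(j)}Y(\cL,w)a\\
&\quad+\sum_{j\ge0}z^{-j-1}Y(\cL,w)A_{(j)}a.
\end{align*}
The two sums have regularized integral zero by (\ref{scaleless}). We integrate
the first term using (\ref{st}). There is no contribution from $w=z$. Only the
terms $w^{p}\bar w^{-1}$ of $Y(\Lambda,w)a$ contribute at $0$ and $\infty$.
Expanding $(z-w)^{-1}$ at these points gives
$$(\bres_{\infty}-\bres_{0})\frac{w^{p}\bar w^{-1}}{z-w}=-z^{p-1}$$
for every $p\in\Z$. Thus $\dot Y(A,z)=-\sum_{p}\Lambda_{[p,-1]}z^{p-1}$, which
is (\ref{Adot}). By Proposition \ref{wardprop},
$\Lambda_{[-j,-1]}B=\cL_{[0,-1]}B=0$. With (\ref{Adot}) and (\ref{Tdot}), this
gives the last assertion.
\epf

\begin{defn}
{\rm An {\it $N=(2,2)$ superconformal structure of central charge $\mathbf c$}
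on a field algebra consists of holomorphic elements $\omega,J,G^{\pm}$ of
weights $(2,0)$, $(1,0)$, $(\frac32,0)$ and antiholomorphic elements
$\bar\omega,\bar J,\bar G^{\pm}$ of the transposed weights, such that:
\begin{enumerate}
\item Within each quadruple, the products $A_{(j)}B$, $j\ge0$, are those of the
$N=2$ superconformal algebra of central charge $\mathbf c$.
\item $\omega_{(0)}=T$ and $\bar\omega_{(0)}=\bar T$.
\item There is one operator $\mathcal N$, divisible by $t$, such that
$\omega_{(1)}=h+\mathcal N$ and $\bar\omega_{(1)}=\bar h+\mathcal N$ in weight
$(h,\bar h)$.
\end{enumerate}}
\end{defn}

By Proposition \ref{wardprop}, the modes $L(n)=\omega_{(n+1)}$, $J(n)=J_{(n)}$,
$G^{\pm}(r)=G^{\pm}_{(r+1/2)}$ and their barred versions then form two
commuting $N=2$ Neveu-Schwarz algebras. Our conventions are
\begin{gather*}
[L(n),G^{\pm}(r)]=(\tfrac n2-r)G^{\pm}(n+r),\qquad
[J(n),G^{\pm}(r)]=\pm G^{\pm}(n+r),\\
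[G^{+}(r),G^{-}(r')]=L(r+r')+\tfrac{r-r'}{2}J(r+r')
+\tfrac{\mathbf c}{6}(r^{2}-\tfrac14)\delta_{r+r',0},
\end{gather*}
and $[G^{\pm}(r),G^{\pm}(r')]=0$. The eigenvalues of $J(0)$ and $\bar J(0)$ are
called {\it charges}.

Now let $(F,m^{(0)})$ be a field algebra over $\C$ with such a structure.
Denote by $D$, $S$, $Q_{0}$ its modes $G^{+}(-\frac12)$, $G^{+}(\frac12)$,
$G^{-}(-\frac12)$, and by $\bar D$, $\bar S$, $\bar Q_{0}$ the barred ones.
These operators do not depend on $t$. Let $\Phi\in F_{1/2,1/2}[[t]]$ have
charges $(-1,-1)$ and satisfy $S\Phi=\bar S\Phi=0$. We apply Theorem
\ref{deform} with
$$\cL=D\bar D\Phi.$$
Using the deformed vertex operators, we put $a\cdot b=a_{[0,0]}b$ and
\begin{equation}\label{Qdef}
\mu=\Phi_{[0,0]},\qquad M=\int_{0}^{t}\mu\,dt,\qquad
Q=Q_{0}-[\bar S,M],\qquad\bar Q=\bar Q_{0}+[S,M].
\end{equation}

\begin{prop}\label{susy}
Suppose that $Q\Phi\equiv\bar Q\Phi\equiv0\pmod{t^{s}}$. Then modulo $t^{s+1}$
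the following hold:
\begin{enumerate}
\item The same eight elements of $F$ form an $N=(2,2)$ superconformal structure
on $(F,m)$, with the same central charge.
\item The modes of $J,G^{+},\bar J,\bar G^{+}$ are independent of $t$.
\item $G^{-}(-\frac12)=Q$ and $\bar G^{-}(-\frac12)=\bar Q$.
\end{enumerate}
Moreover, modulo $t^{s}$,
\begin{equation}\label{TT}
\dot G^{-}_{(j)}=-[\bar S,\Phi_{[-j,0]}],\qquad
\dot{\bar G}{}^{-}_{(j)}=[S,\Phi_{[0,-j]}].
\end{equation}
\end{prop}
\pf
The case $s=0$ is trivial. By induction we may assume Parts 1--3 modulo
$t^{s}$, and we compute modulo $t^{s}$.

Put $\Lambda=\bar D\Phi$, so that $\cL=D\Lambda$. Barred and unbarred modes
supercommute, so $S\Lambda=Q\Lambda=0$ and $J(0)\Lambda=-\Lambda$. The left
weight of $\Lambda$ is $\frac12$, so $J(1)\Lambda=L(1)\Lambda=0$. From
$[S,Q]=L(0)+\frac12J(0)$ and $[J(1),Q]=-G^{-}(\frac12)$ we obtain
$L(0)\Lambda=\frac12\Lambda$ and $G^{-}(\frac12)\Lambda=0$. Commuting modes
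past $D$ now gives
\begin{alignat*}{3}
G^{+}_{(0)}\cL&=0,&\qquad G^{+}_{(1)}\cL&=-DS\Lambda=0,\\
J_{(0)}\cL&=0,& J_{(1)}\cL&=S\Lambda=0,\\
G^{-}_{(0)}\cL&=T\Lambda,& G^{-}_{(1)}\cL&=(L(0)-\tfrac12J(0))\Lambda=\Lambda,\\
\omega_{(0)}\cL&=T\cL,&\omega_{(1)}\cL&=\cL,&\qquad\omega_{(2)}\cL&=S\Lambda=0.
\end{alignat*}
All higher products vanish because weights are nonnegative. So Lemma
\ref{current} applies to $G^{+}$, $J$, $G^{-}$, $\omega$, with its $\Lambda$
equal to $0$, $0$, $\bar D\Phi$, $\cL$, respectively. Since
$\cL=\bar D(-D\Phi)$, its conjugate applies to $\bar G^{+}$, $\bar J$,
$\bar G^{-}$, $\bar\omega$, with $0$, $0$, $-D\Phi$, $\cL$.

Consequently, modulo $t^{s+1}$, the eight elements remain holomorphic or
antiholomorphic, and Part 2 holds. The relations of the $N=2$ algebra are
linear relations among $\one$, the generators $B$, and the elements $TB$ and
$A_{(j)}B$. By the lemma, they persist. By (\ref{Adot}) and (\ref{Tdot}), the
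operators $\omega_{(0)}$ and $T$ have the same derivative, and so do
$\bar\omega_{(0)}$ and $\bar T$. Both $\omega_{(1)}$ and $\bar\omega_{(1)}$
have derivative $-\cL_{[-1,-1]}$. This proves Part 1.

By (\ref{comm}), its conjugate and $S\Phi=\bar S\Phi=0$,
$$[\bar S,Y(\Phi,w)]=\bar w\,Y(\bar D\Phi,w),\qquad
[S,Y(\Phi,w)]=w\,Y(D\Phi,w).$$
So (\ref{Adot}) and its conjugate become (\ref{TT}). Integrating the case $j=0$
gives Part 3.
\epf

\section{A sheaf of field algebras on a Hermitian manifold}

In this section, we construct the sigma model on a complex manifold $X$ of
dimension $d$ with a Hermitian metric $g$. Repeated indices are summed.

We recall the chiral de Rham complex $\cdr$ from \cite[Sections 3 and 4]{MSV}.
In a chart with coordinates $x^{i}$ it is $\cO_{X}\otimes W$. Here $W$ is the
free supercommutative algebra on even generators $\beta_{i,-n}$,
$\gamma^{i}_{-n}$ of weight $n\in\Z_{+}$ and odd generators $b_{i,-r}$,
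$c^{i}_{-r}$ of weight $r\in\frac12+\N$. The modes satisfy
$$[\beta_{i,n},\gamma^{j}_{n'}]=\delta_{i}^{j}\delta_{n+n',0},\qquad
[b_{i,r},c^{j}_{r'}]=\delta_{i}^{j}\delta_{r+r',0},\qquad
\gamma^{i}_{0}=x^{i},\qquad\beta_{i,0}=\p_{i}.$$
We abbreviate $\beta_{i,-1}$, $b_{i,-1/2}$, $c^{i}_{-1/2}$ to $\beta_{i}$,
$b_{i}$, $c^{i}$. The elements $G^{+}=\beta_{i}c^{i}$ and
$G^{-}=\gamma^{i}_{-1}b_{i}$ generate an $N=2$ superconformal algebra of
central charge $3d$, with $J=c^{i}b_{i}$ and
\begin{equation}\label{modes}
G^{+}(r)=\sum_{n}\beta_{i,n}c^{i}_{r-n},\qquad
G^{-}(r)=-\sum_{n}n\,\gamma^{i}_{n}b_{i,r-n}.
\end{equation}
The charge counts the generators $c$ minus the generators $b$. These local
vertex superalgebras glue to a sheaf. The gluing preserves weight and charge,
and $b_{i}$ transforms as $\p/\p x^{i}$. By \cite[Theorem 4.2]{MSV}, $G^{-}$ is
invariant under a change of coordinates, while $G^{+}$ and $J$ change by total
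derivatives that vanish if the Jacobian determinant is constant. In particular,
the zero modes $D$ and $J(0)$ are always globally defined.

Let $\bar W$ be the copy of $W$ for the conjugate manifold $\bar X$. The
following sheaf is the chiral-antichiral de Rham complex of \cite{FLN}.

\begin{lemma}\label{base}
The sheaves $C^{\infty}_{X}\otimes W\otimes\bar W$ on the charts glue to a
sheaf $\F$ of field algebras over $\C$, with derivations $D$, $\bar D$, $J(0)$,
$\bar J(0)$. An atlas with locally constant Jacobian determinants gives $\F$ an
$N=(2,2)$ superconformal structure of central charge $3d$.
\end{lemma}
\pf
By the rationality, commutativity and associativity properties of vertex
algebras \cite{FHL}, the rational functions defined by
$Y(a_{1},z_{1})\cdots Y(a_{n},z_{n})\one$ make $\cdr$ a sheaf of field
algebras. For fixed input and output weights, their degrees and pole orders are
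bounded, so they lie in a fixed finite-dimensional subspace of $\cO_{n}$. The
same holds for the tensor product of $\cdr$ with $\Omega^{\rm ch}_{\bar X}$,
where the second factor is evaluated at the points $\bar z_{i}$.

In charts and in fixed weights, the coefficients of these functions are
holomorphic polydifferential operators. The transition maps and the modes of
$G^{\pm}$, $J$, $\omega$ are holomorphic differential operators. Reading the
derivatives on $X$ and $\bar X$ as $\p/\p x^{i}$ and $\p/\p\bar x^{j}$, we let
all these operators act on smooth functions on $X$. A polydifferential operator
is determined by its values on polynomials in $x$ and $\bar x$. So the cocycle
condition, the compatibility of the transition maps with the $m_{n}$, and the
axioms all remain true. Each of them is an identity between such operators in
fixed weights.
\epf

Let $\A^{p,q}\subset\F(X)$ be the subspace of weight $(\frac p2,\frac q2)$ and
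charges $(-p,-q)$, and let $\A=\coprod\A^{p,q}$. Its elements involve only the
generators $b_{i}$ and $\bar b_{j}$. Thus $\A^{p,q}$ is the space of smooth
sections of $\Lambda^{p}T^{1,0}X\otimes\Lambda^{q}T^{0,1}X$, and the undeformed
product $a\cdot b$ on $\A$ is the exterior product $ab$. The inverse metric
gives an element
$$\kappa=g^{i\bar j}\,\bar b_{j}b_{i}\in\A^{1,1}.$$
By (\ref{modes}),
\begin{equation}\label{lagr}
D\bar D\kappa=(\beta_{i}+c^{k}b_{i}\p_{k})\Theta^{i},\qquad
\Theta^{i}=(\bar\beta_{j}+\bar c^{l}\bar b_{j}\p_{\bar l})\,g^{i\bar j}.
\end{equation}
This is $g^{i\bar j}\beta_{i}\bar\beta_{j}$ with its supersymmetric completion,
the interaction term of the sigma model in first-order form \cite{LMZ},
\cite{FLN}. Classically, eliminating $\beta$ and $\bar\beta$ gives the usual
action with metric $g/t$ and a $B$-field proportional to the fundamental form
of $g$.

\begin{thm}\label{hermitian}
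Let $\Phi\in\A^{1,1}[[t]]$ be congruent to $\kappa$ modulo $t$. Deformation by
$\cL=D\bar D\Phi$ makes $\F[[t]]$ a sheaf of field algebras over $\C[[t]]$,
with derivations $D$, $\bar D$, $J(0)$, $\bar J(0)$. It has the following
properties:
\begin{enumerate}
\item For smooth functions $f$ and $f'$,
$$P_{0,0}Y(f,z)f'=ff'-t\log|z|^{2}\,g^{i\bar j}
(\p_{i}f\,\p_{\bar j}f'+\p_{\bar j}f\,\p_{i}f')+O(t^{2}).$$
\item The coordinates satisfy the field equation
$\bar Tx^{i}=-t\,\Theta^{i}+O(t^{2})$.
\item The cohomology of $\bar D$ on $\F(X)[[t]]$ is $H^{*}(X,\cdr)[[t]]$. The
operations induced on it by the $m_{n}$ are independent of $t$.
\end{enumerate}
\end{thm}
\pf
Apply Theorem \ref{deform} on each open set. By functoriality, the resulting
structures are compatible with restriction. The four derivations annihilate
$\cL$, so they remain derivations.

At $t=0$, only the term $\beta_{i}\bar\beta_{j}g^{i\bar j}$ of (\ref{lagr})
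contributes to $P_{0,0}m_{3}(\cL,w;f,z;f',0)$. The result is obtained by
applying
$$\Bigl(\frac{\p_{i}\otimes1}{w-z}+\frac{1\otimes\p_{i}}{w}\Bigr)
\Bigl(\frac{\p_{\bar j}\otimes1}{\bar w-\bar z}+\frac{1\otimes\p_{\bar j}}{\bar w}\Bigr)$$
to $f\otimes f'$, multiplying the two factors, and contracting with
$g^{i\bar j}$. Using (\ref{st}) with the primitives $\ell(w-z)/(w-z)$ and
$\ell(w)/(w-z)$, we find
$$\rint_{w}\frac{1}{|w-z|^{2}}=0,\qquad
\rint_{w}\frac{1}{(w-z)\bar w}=-\ell(z).$$
Together with (\ref{scaleless}) and conjugation, this gives Part 1. Part 2
follows from (\ref{Tdot}), since $\cL_{[-1,0]}x^{i}=\Theta^{i}$ at $t=0$.

In a chart and at $t=0$, we have
$[\bar D,\bar G^{-}(\frac12)]=\bar L(0)-\frac12\bar J(0)$. So $\bar D$ is exact
on the nonzero eigenspaces of this operator. The kernel is
$C^{\infty}_{X}\otimes W\otimes\Lambda[\bar c^{1},\dots,\bar c^{d}]$, on which
$\bar D$ is the Dolbeault operator $\bar c^{j}\p_{\bar j}$. Thus $(\F,\bar D)$
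is a resolution of $\cdr$. Each homogeneous part of $\F$ is locally a sheaf of
smooth vector-valued functions and is therefore soft. This computes the
cohomology. If the $a_{i}\in\F(X)$ are $\bar D$-closed, then by (\ref{flow})
$$\dot m_{n}(a,z)=-\bar D\rint_{w}m_{1+n}(D\Phi,w;a,z),$$
which is exact.
\epf

Part 3 is the description of the half-twisted sigma model proposed by Kapustin
\cite{K} and Witten \cite{W}.

\section{An $N=(2,2)$ superconformal structure for a Calabi-Yau manifold}

In this section, $X$ is compact and $g$ is a Ricci-flat K\"ahler metric. By
Yau's theorem \cite{Y}, every K\"ahler class contains such a metric when
$c_{1}(X)=0$ in real cohomology.

Locally $\log\det(g_{i\bar j})$ is pluriharmonic, so $X$ is covered by charts
in which $\det(g_{i\bar j})=1$. The Jacobian determinants between these charts
are holomorphic of modulus one, hence locally constant. We give $\F$ the
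superconformal structure of Lemma \ref{base} for this atlas. By (\ref{modes}),
on $\A$ we have
\begin{equation}\label{onA}
Q_{0}=\bar Q_{0}=0,\qquad S=\p_{i}\frac{\p}{\p b_{i}},\qquad
\bar S=\p_{\bar j}\frac{\p}{\p\bar b_{j}}.
\end{equation}
We identify $\A^{p,q}$ with the forms of type $(q,p)$ by the algebra
isomorphism
$$d\bar x^{j}=-g^{i\bar j}b_{i},\qquad dx^{i}=-g^{i\bar j}\bar b_{j}.$$
Then $\kappa=g_{i\bar j}\,dx^{i}\wedge d\bar x^{j}$.

\begin{lemma}\label{kahler}
On $\A$ we have $S=\bar\p^{*}$, $\bar S=\p^{*}$, $[\bar S,\kappa]=-\bar\p$ and
$[S,\kappa]=\p$.
\end{lemma}
\pf
The Christoffel symbols of $g$ have pure type, are symmetric, and satisfy
$\Gamma^{i}_{ik}=\p_{k}\log\det(g_{i\bar j})=0$. So the derivatives in
(\ref{onA}) may be replaced by covariant derivatives. Under our identification,
$\p/\p b_{i}$ is contraction with $-g^{i\bar j}\p_{\bar j}$, and
$\p/\p\bar b_{j}$ is contraction with $-g^{i\bar j}\p_{i}$. This gives the
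standard formulas for $\bar\p^{*}$ and $\p^{*}$. The last two formulas are the
K\"ahler identities.
\epf

Let $\Box=[\bar\p,\bar\p^{*}]=[\p,\p^{*}]$. Its Green operator $\Box^{-1}$
commutes with $\p$, $\bar\p$ and their adjoints.

Let $\Phi\in\A^{1,1}[[t]]$ satisfy $\Phi\equiv\kappa\pmod t$ and
$S\Phi=\bar S\Phi=0$. The deformed product preserves weights and charges, so
the operators (\ref{Qdef}) preserve $\A[[t]]$. There $\mu=\kappa+O(t)$, and
Lemma \ref{kahler} gives
\begin{equation}\label{Qlead}
Q=t\bar\p+O(t^{2}),\qquad\bar Q=t\p+O(t^{2}).
\end{equation}
Moreover,
\begin{equation}\label{QPhi}
Q\Phi=-\bar S(M\Phi),\qquad\bar Q\Phi=S(M\Phi).
\end{equation}
The next lemma is the key step.

\begin{lemma}\label{closed}
Suppose that $Q\Phi=t^{s}E'+O(t^{s+1})$ and $\bar Q\Phi=t^{s}E''+O(t^{s+1})$,
where $s\ge1$. Then there is $\chi\in\A^{1,1}$, orthogonal to the harmonic
forms, such that
$$S\chi=\bar S\chi=0,\qquad\bar\p\chi=E',\qquad\p\chi=E''.$$
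\end{lemma}
\pf
Let $\Xi\in\A^{2,2}$ be the coefficient of $t^{s}$ in $M\Phi$. By (\ref{QPhi}),
$E'=-\bar S\Xi$ and $E''=S\Xi$. Hence $E'$ and $E''$ have no harmonic part, and
$$\bar SE'=0,\qquad SE''=0,\qquad SE'=\bar SE''.$$

We claim that $\bar\p E'=0$. By Proposition \ref{susy} and (\ref{comm}), modulo
$t^{s+1}$ the operator $Q$ has square zero, anticommutes with $\bar S$, and is
a derivation of the product $a\cdot b$. Differentiating the hypothesis in $t$
and using $\dot Q=-[\bar S,\mu]$, we obtain
$$-\bar S(\Phi\cdot\Phi)+Q\dot\Phi=s\,t^{s-1}E'+O(t^{s}).$$
Now apply $Q$, which is divisible by $t$. Modulo $t^{s+1}$, the right-hand side
becomes $s\,t^{s}\bar\p E'$. The left-hand side becomes
$$\bar S\bigl((Q\Phi)\cdot\Phi+\Phi\cdot(Q\Phi)\bigr)
\equiv2t^{s}\bar S(\kappa E')=2t^{s}[\bar S,\kappa]E'=-2t^{s}\bar\p E'.$$
Thus $(s+2)\bar\p E'=0$, proving the claim.

In the same way, we apply $\bar Q$ to
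$S(\Phi\cdot\Phi)+\bar Q\dot\Phi=s\,t^{s-1}E''+O(t^{s})$. This gives
$-2[S,\kappa]E''=s\,\p E''$, so $\p E''=0$.

Put $\chi=\Box^{-1}SE'=\Box^{-1}\bar SE''$. The two expressions show that
$S\chi=\bar S\chi=0$. Finally,
$\bar\p\chi=\Box^{-1}\bar\p\bar\p^{*}E'=\Box^{-1}\Box E'=E'$, and likewise
$\p\chi=E''$.
\epf

We can now prove the main theorem.

\begin{thm}\label{main}
Let $X$ be a compact complex manifold of dimension $d$ with a Ricci-flat
K\"ahler metric $g$. Let $\eta_{1},\eta_{2},\dots$ be harmonic $(1,1)$-forms.
There is a unique series $\Phi=\kappa+\sum_{j\ge1}t^{j}\Phi_{j}$ in
$\A^{1,1}[[t]]$ such that $\Phi_{j}$ has harmonic part $\eta_{j}$ and
\begin{equation}\label{qcy}
S\Phi=\bar S\Phi=0,\qquad S(M\Phi)=\bar S(M\Phi)=0.
\end{equation}
For this $\Phi$, the sheaf of field algebras in Theorem \ref{hermitian} has an
$N=(2,2)$ superconformal structure of central charge $3d$ over $\C[[t]]$. On
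$\A^{p,q}[[t]]$ its modes satisfy
\begin{alignat*}{3}
G^{+}(\tfrac12)&=\bar\p^{*},&\quad G^{-}(-\tfrac12)&=t\bar\p+O(t^{2}),&\quad
L(0)&=\tfrac p2+t\,\Box+O(t^{2}),\\
\bar G^{+}(\tfrac12)&=\p^{*},&\bar G^{-}(-\tfrac12)&=t\p+O(t^{2}),&
\bar L(0)&=\tfrac q2+t\,\Box+O(t^{2}).
\end{alignat*}
\end{thm}
\pf
By (\ref{QPhi}), given the first two equations in (\ref{qcy}), the other two
say that $Q\Phi=\bar Q\Phi=0$. By Theorem \ref{deform} and (\ref{Qdef}), the
series $M\Phi$ modulo $t^{s}$ depends only on $\Phi$ modulo $t^{s-1}$. The form
$\kappa$ is parallel, so $S\kappa=\bar S\kappa=0$. By (\ref{Qlead}), we also
have $Q\Phi\equiv\bar Q\Phi\equiv0\pmod{t^{2}}$ for $\Phi=\kappa$.

Let $s\ge2$. Suppose that $\Phi=\kappa+\cdots+t^{s-2}\Phi_{s-2}$ is annihilated
by $S$ and $\bar S$ and satisfies $Q\Phi\equiv\bar Q\Phi\equiv0\pmod{t^{s}}$.
Let $E'$, $E''$, $\chi$ be as in Lemma \ref{closed}. Replace $\Phi$ by
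$\Phi+t^{s-1}\xi$, where $\xi\in\A^{1,1}$ and $S\xi=\bar S\xi=0$. The maps
$m_{n}$ do not change modulo $t^{s}$. So on $\A[[t]]$ the operator $\mu$
changes by $t^{s-1}\xi+O(t^{s})$, and $M$ changes by $t^{s}\xi/s+O(t^{s+1})$.
Since $M=t\kappa+O(t^{2})$, the series $M\Phi$ changes by
$$t^{s}\Bigl(1+\frac1s\Bigr)\kappa\xi+O(t^{s+1}).$$
By (\ref{QPhi}) and Lemma \ref{kahler}, the coefficients of $t^{s}$ in $Q\Phi$
and $\bar Q\Phi$ become
$$\bar\p\Bigl(\chi+\frac{s+1}{s}\xi\Bigr)\qquad\mbox{and}\qquad
\p\Bigl(\chi+\frac{s+1}{s}\xi\Bigr).$$
The form in parentheses is annihilated by $\p^{*}$ and $\bar\p^{*}$. So both
coefficients vanish if and only if this form is harmonic. The only solution
with harmonic part $\eta_{s-1}$ is
$$\Phi_{s-1}=\xi=\eta_{s-1}-\frac{s}{s+1}\,\chi.$$
By induction, $\Phi$ exists and is unique.

Proposition \ref{susy} now applies for every $s$ and on every open subset of
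$X$. This gives the superconformal structure. The formulas for the modes follow
from that proposition, Lemma \ref{kahler}, (\ref{Qlead}), and the relation
$[S,Q]=L(0)+\frac12J(0)$ with its barred version.
\epf

\begin{rema}
{\rm The series $\sum t^{j}\eta_{j}$ plays the role of a formal variation of the
complexified K\"ahler class. When all $\eta_{j}$ are zero, no choice remains.
So the construction is functorial for holomorphic isometries.}
\end{rema}

\begin{rema}
{\rm The hypothesis on $g$ is forced by (\ref{qcy}). Let $g$ be any Hermitian
metric, and fix an atlas with locally constant Jacobian determinants. At lowest
order, (\ref{qcy}) gives $S\kappa=S(\kappa^{2})=0$. By (\ref{onA}), this says
that $\p_{i}g^{i\bar j}=0$ and that $g^{i\bar j}\p_{i}g^{k\bar l}$ is symmetric
in $j$ and $l$. The symmetry is equivalent to
$\p_{i}g_{k\bar l}=\p_{k}g_{i\bar l}$, the K\"ahler condition. Given this,
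$\p_{i}g^{i\bar j}=-g^{k\bar j}\p_{k}\log\det(g_{i\bar l})$. So the determinant
is locally constant and $g$ is Ricci-flat.}
\end{rema}

\section{Modules generated by eigenforms and correlation functions}

In this section, we study the algebra $F[[t]]=\F(X)[[t]]$ given by Theorem
\ref{main}. We call an element of $\A[[t]]$ an {\it antichiral primary} if it
is annihilated by $Q$, $\bar Q$, $S$ and $\bar S$.

\begin{thm}\label{spectrum}
Let $E_{\theta}\subset\A$ be the eigenspace of $\Box$ with eigenvalue $\theta$.
\begin{enumerate}
\item $E_{\theta}$ lifts canonically to a free direct summand $K_{\theta}$ of
$\A[[t]]$. This summand generates a module for the two $N=2$ algebras whose
homogeneous subspaces have finite rank. On this module, $L(0)$ and $\bar L(0)$
act in weight $(h,\bar h)$ as $h+t\theta+O(t^{2})$ and
$\bar h+t\theta+O(t^{2})$.
\item $K_{0}$ is the space of antichiral primaries. In particular, those of
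charges $(-p,-q)$ form a free $\C[[t]]$-module whose rank is the Hodge number
$h^{q,p}(X)$.
\end{enumerate}
\end{thm}
\pf
On $\A[[t]]$ we have $\mathcal N=[S,Q]=[\bar S,\bar Q]$. Put
$H=\mathcal N/t-\theta=\Box-\theta+O(t)$. The operator $\Box-\theta$ is zero on
the finite-dimensional space $E_{\theta}$ and is invertible on the smooth forms
orthogonal to it. So the off-diagonal blocks of $H$ can be removed order by
order, by conjugating with an operator $1+O(t)$. We obtain a decomposition
$\A[[t]]=K_{\theta}\oplus K'_{\theta}$ such that
$HK_{\theta}\subset tK_{\theta}$ and $H$ is invertible on $K'_{\theta}$. It is
canonical, because $K_{\theta}$ is the set of $a$ with $H^{k}a\to0$
$t$-adically and $K'_{\theta}=\bigcap_{k}\operatorname{Im}H^{k}$.

The operator $\mathcal N$ commutes with all modes of the two $N=2$ algebras.
Hence both summands are stable under $S$, $Q$, $L(0)$, $J(0)$ and their barred
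versions. On $F$ the operator $2h+J(0)$ is nonnegative, and it vanishes on
$\A$. So $\A[[t]]$ is annihilated by $L(n)$ and $J(n)$ for $n\ge1$, by
$G^{+}(r)$ for $r\ge\frac32$, by $G^{-}(r)$ for $r\ge\frac12$, and by their
barred versions. All remaining modes raise the weight. Part 1 now follows from
the Poincar\'e-Birkhoff-Witt theorem.

On $K'_{0}$ the operator $[S,Q/t]=\mathcal N/t$ is invertible, so $S$ is exact
there. Therefore the cohomology of $S$ on $K_{0}$ equals its cohomology on
$\A[[t]]$. Since $S=\bar\p^{*}$, this is $E_{0}[[t]]$, which has the same rank
as $K_{0}$. Hence $S$ vanishes on $K_{0}$, and so does $\bar S$ by the same
argument. For $a\in K_{0}$, we now get from (\ref{Qdef}) that
$$Qa=-\bar SMa\in K_{0}\cap\bar SK'_{0}=0.$$
Similarly $\bar Qa=0$. Conversely, an antichiral primary is annihilated by
$\mathcal N$ and so lies in $K_{0}$.
\epf

Finally we pass to numerical correlation functions. Let $\tau(a)$ be the
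integral of the function $P_{0,0}a$ over $X$ with respect to the volume form of
$g$. Put
$$\langle a_{1}(z_{1})\cdots a_{n}(z_{n})\rangle=\tau(m_{n}(a,z))\in\cP_{n}[[t]].$$

\begin{thm}
These functions satisfy the Ward identities of the M\"obius group: for
$k=0,1,2$,
$$\sum_{i=1}^{n}\sum_{l=0}^{k}\binom kl z_{i}^{k-l}
\bigl\langle a_{1}(z_{1})\cdots(L(l-1)a_{i})(z_{i})\cdots a_{n}(z_{n})\bigr\rangle=0,$$
and likewise with $\bar L$ and $\bar z_{i}$.
\end{thm}
\pf
Expanding (\ref{ward}) for $A=\omega$ at infinity, we see that the left-hand
side is $\tau(L(k-1)m_{n}(a,z))$. So it suffices to show that $\tau L(-1)$,
$\tau L(0)$ and $\tau L(1)$ vanish. For $L(-1)$ this follows from the weights.

The weight $(0,0)$ components of the images of $S$ and $\bar S$ are
divergences, so $\tau S=\tau\bar S=0$. On functions $L(0)=SQ$, and hence
$\tau L(0)=0$.

Since $L(1)=[S,G^{-}(\frac12)]$, it remains to show that $\tau G^{-}(\frac12)$
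vanishes on $F_{1/2,0}$. At $t=0$ the operator $G^{-}(\frac12)$ is zero on this
space, by (\ref{modes}). By (\ref{TT}), its derivative is
$-[\bar S,\Phi_{[-1,0]}]$. This equals $-\bar S\Phi_{[-1,0]}$ on $F_{1/2,0}$,
because $\bar S$ lowers the right weight. So it is annihilated by $\tau$. The
barred identities are proved in the same way.
\epf

\begin{thebibliography}{CHSW}

\bibitem[ACG]{ACG} L. Alvarez-Gaum\'e, S. Coleman and P. Ginsparg, Finiteness of
Ricci flat $N=2$ supersymmetric $\sigma$-models, {\it Comm. Math. Phys.}
{\bf 103} (1986), 423--430.

\bibitem[B1]{B1} F. Brown, Multiple zeta values and periods of moduli spaces
$\overline{\mathfrak M}_{0,n}$, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 42}
(2009), 371--489; arXiv:math/0606419.

\bibitem[B2]{B2} F. Brown, Polylogarithmes multiples uniformes en une variable,
{\it C. R. Math. Acad. Sci. Paris} {\bf 338} (2004), 527--532.

\bibitem[CHSW]{CHSW} P. Candelas, G. Horowitz, A. Strominger and E. Witten,
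Vacuum configurations for superstrings, {\it Nucl. Phys.} {\bf B258} (1985),
46--74.

\bibitem[C]{C} K.-T. Chen, Iterated path integrals, {\it Bull. Amer. Math. Soc.}
{\bf 83} (1977), 831--879.

\bibitem[DL]{DL} M. De Wilde and P. Lecomte, Existence of star-products and of
formal deformations of the Poisson Lie algebra of arbitrary symplectic
manifolds, {\it Lett. Math. Phys.} {\bf 7} (1983), 487--496.

\bibitem[D]{D} L. Dixon, Some world-sheet properties of superstring
compactifications, on orbifolds and otherwise, in: {\it Superstrings, Unified
Theories and Cosmology 1987}, World Scientific, 1988.

\bibitem[FHQ]{FHQ} Q. Fang, Y.-Z. Huang and F. Qi, Boson-fermion meromorphic
open-string vertex algebras and their canonically twisted modules,
arXiv:2607.05817.

\bibitem[FLN]{FLN} E. Frenkel, A. Losev and N. Nekrasov, Instantons beyond
topological theory II, arXiv:0803.3302.

\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic
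approaches to vertex operator algebras and modules, {\it Mem. Amer. Math. Soc.}
{\bf 104} (1993).

\bibitem[GW]{GW} R. Grady and B. Williams, Homotopy RG flow and the non-linear
$\sigma$-model, in: {\it Topology and Quantum Theory in Interaction}, Contemp.
Math. {\bf 718}, 2018.

\bibitem[GVZ]{GVZ} M. Grisaru, A. van de Ven and D. Zanon, Four-loop
$\beta$-function for the $N=1$ and $N=2$ supersymmetric non-linear sigma model
in two dimensions, {\it Phys. Lett.} {\bf B173} (1986), 423--428.

\bibitem[GM]{GM} R. Guida and N. Magnoli, All order I.R. finite expansion for
short distance behavior of massless theories perturbed by a relevant operator,
{\it Nucl. Phys.} {\bf B471} (1996).

\bibitem[He]{He} R. Heluani, Supersymmetry of the chiral de Rham complex 2:
commuting sectors, {\it Int. Math. Res. Not.} (2009), 953--987.

\bibitem[HH]{HH} J. Holland and S. Hollands, Associativity of the operator
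product expansion, {\it J. Math. Phys.} {\bf 56} (2015), 122303.

\bibitem[Ho]{Ho} S. Hollands, Action principle for OPE, arXiv:1710.05601.

\bibitem[H1]{H1} Y.-Z. Huang, Meromorphic open-string vertex algebras,
{\it J. Math. Phys.} {\bf 54} (2013), 051702.

\bibitem[H2]{H2} Y.-Z. Huang, Meromorphic open-string vertex algebras and
Riemannian manifolds, arXiv:1205.2977.

\bibitem[H3]{H3} Y.-Z. Huang, Some open problems in mathematical
two-dimensional conformal field theory, arXiv:1606.04493.

\bibitem[HK]{HK} Y.-Z. Huang and L. Kong, Full field algebras, {\it Comm. Math.
Phys.} {\bf 272} (2007), 345--396; arXiv:math/0511328.

\bibitem[K]{K} A. Kapustin, Chiral de Rham complex and the half-twisted
sigma-model, arXiv:hep-th/0504074.

\bibitem[LMZ]{LMZ} A. Losev, A. Marshakov and A. Zeitlin, On first-order
formalism in string theory, {\it Phys. Lett.} {\bf B633} (2006), 375--381.

\bibitem[MSV]{MSV} F. Malikov, V. Schechtman and A. Vaintrob, Chiral de Rham
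complex, {\it Comm. Math. Phys.} {\bf 204} (1999), 439--473.

\bibitem[Mo]{Mo} Y. Moriwaki, Two-dimensional conformal field theory, full
vertex algebra and current-current deformation, arXiv:2007.07327.

\bibitem[Ne]{Ne} N. Nekrasov, Lectures on curved beta-gamma systems, pure
spinors, and anomalies, arXiv:hep-th/0511008.

\bibitem[NS]{NS} D. Nemeschansky and A. Sen, Conformal invariance of
supersymmetric $\sigma$-models on Calabi-Yau manifolds, {\it Phys. Lett.}
{\bf B178} (1986), 365--369.

\bibitem[Ng]{Ng} T. Nguyen, Quantization of the nonlinear sigma model
revisited, {\it J. Math. Phys.} {\bf 57} (2016), 082301.

\bibitem[RSZ]{RSZ} K. Ranganathan, H. Sonoda and B. Zwiebach, Connections on the
state-space over conformal field theories, {\it Nucl. Phys.} {\bf B414} (1994),
405--460.

\bibitem[Ti]{Ti} G. Tian, Smoothness of the universal deformation space of
compact Calabi-Yau manifolds and its Petersson-Weil metric, in:
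{\it Mathematical Aspects of String Theory}, World Scientific, 1987, 629--646.

\bibitem[To]{To} A. Todorov, The Weil-Petersson geometry of the moduli space of
$SU(n\ge3)$ (Calabi-Yau) manifolds I, {\it Comm. Math. Phys.} {\bf 126} (1989),
325--346.

\bibitem[VZ]{VZ} P. Vanhove and F. Zerbini, Single-valued hyperlogarithms,
correlation functions and closed string amplitudes, arXiv:1812.03018.

\bibitem[W]{W} E. Witten, Two-dimensional models with $(0,2)$ supersymmetry:
perturbative aspects, arXiv:hep-th/0504078.

\bibitem[Y]{Y} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold
and the complex Monge-Amp\`ere equation I, {\it Comm. Pure Appl. Math.}
{\bf 31} (1978), 339--411.

\bibitem[Z]{Z} A. Zeitlin, Perturbed beta-gamma systems and complex geometry,
arXiv:0708.0682.

\end{thebibliography}

\end{document}
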